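\documentclass[11pt]{amsart}
\usepackage[text={450pt,575pt},centering]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{label=(\roman*),font=\upshape}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
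\newcommand{\fJ}{\mathfrak J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Mutations and toric deformations in all degrees]{Mutations, theta functions, and deformations of toric varieties in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A mutation of a Laurent polynomial gives a homogeneous deformation of the toric variety attached to its Newton polytope. We prove that, in any dimension, all these deformations fit into one flat formal family over a smooth base. In the other direction, we attach a Laurent polynomial to each component of the versal base of a toric Fano pair. It follows that the dimension of this base is the largest number of mutations of a Laurent polynomial on the given polytope. Maximally mutable polynomials yield irreducible components, and rigid ones yield Fano varieties with terminal singularities.
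\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The first order deformations of a toric variety are graded by the character lattice. Inside one degree they are governed by Minkowski sums. This paper is about the way deformations from different degrees interact.

\subsection{One degree at a time}
Let $X$ be the affine toric variety of a cone $\sigma$, and let $R$ be a primitive character. Minkowski decompositions of the polyhedron $\sigma\cap[R=1]$ produce deformations of $X$ in degree $-R$, see \cite{Alt00}. For isolated Gorenstein singularities of dimension at least three only one degree occurs, and this leads to the whole versal deformation \cite{Alt97}. For general $\sigma$, Altmann, Constantinescu and Filip organised the decompositions into a universal extension of semigroups \cite{ACF1}. Under assumptions on the edges they deduced versality in degree $-R$ \cite{ACF2}. Recently Filip treated all multiples of an arbitrary $R$ \cite{Fil2}.

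So a single ray of degrees is understood. Usually, however, many rays contribute. One then has to decide which homogeneous deformations can be performed simultaneously.

\subsection{Bringing in Laurent polynomials}
The standard hexagon is a sum of two triangles, and also a sum of three segments. These decompositions are visible in the factorisations
\[
(1+x+y)(1+x^{-1}+y^{-1})\qquad\text{and}\qquad(1+x)(1+y^{-1})(1+x^{-1}y),
\]
whose expansions differ only in the constant term. Thus the coefficients of a Laurent polynomial can select a decomposition. The analogue of a factorisation in an arbitrary degree is a \emph{mutation} \cite{ACGK}, and each mutation gives a one-parameter deformation \cite{Ilt,Pet}.

Mirror symmetry predicts that the mutations of one Laurent polynomial belong together. Polynomials with as many mutations as possible should describe components of deformation spaces. Those which are determined by their mutations should describe Fano varieties with terminal singularities. See \cite{CFP,CKPT,Cor} for these conjectures. The closest known result is due to Filip \cite{Fil1}. For a polynomial in two variables he combined the mutations into a deformation of the associated Gorenstein toric threefold, by mutating until the obstructions vanish for degree reasons. Corti, Hacking and Petracci \cite{CHP} smoothed Gorenstein toric Fano threefolds starting from admissible Minkowski decompositions of the facets.

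\subsection{Combining the degrees}
Our main result is Theorem~\ref{thm-main}. It says that the mutations of an arbitrary Laurent polynomial, in any number of variables, are simultaneously unobstructed. No assumption is made on the polytope or on the mutation factors. The proof fills Sections~\ref{sec-discs} and~\ref{sec-theta}.

The deformed algebra has a basis of theta functions, which count discs. This idea comes from \cite{GHK,GHKK,GS,KY}. So do the recovery of a product from constant terms and the use of regular functions to obtain convexity. In particular, Keel and Yu \cite{KY} construct such an algebra for smooth affine log Calabi--Yau varieties containing a torus. Its use for toric deformations was proposed in \cite{CFP}. The variety defined by a set of mutations need not have a smooth affine model, and the mutation factors are typically in special position. We therefore work directly in the torus, where rational curves are given by formulae. The resulting argument needs only intersection numbers and the argument principle.

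\subsection{Going back}
For toric Fano varieties we also pass from deformations to Laurent polynomials. In Section~\ref{sec-potential} we define the \emph{potential} of a deformation by multiplicities in a space of arcs. It is modelled on the disc potentials of symplectic geometry and their wall-crossing \cite{NNU,PT}. The rings involved are relative versions of the formal neighbourhoods of arcs in \cite{Dri,BS}.

Comparing the two constructions gives our second main result, Theorem~\ref{thm-fano}. It computes the dimension of the versal base of any toric Fano pair. It also shows that maximally mutable polynomials give irreducible components, and that rigid ones give terminal Fano varieties. Corollary~\ref{cor-compatible} decides which homogeneous deformations lie in a common irreducible family.

We use one-step versions of maximality and rigidity, which are compared with those of \cite{CKPT} in Remark~\ref{rem-CKPT}. We do not prove that every component arises from a Laurent polynomial, and we do not discuss quantum periods.

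\section{Mutations and the families they define}\label{sec-statements}

\subsection{Elementary mutations}
We work over $\CC$. Let $N$ be a lattice of rank $d$ with dual $M$. Laurent polynomials are elements of $\CC[N]$, with monomials $x^n$. They are functions on $T^\vee=M\otimes\CC^*$. The monomials on the dual torus $T=\Spec\CC[M]$ are written $\chi^m$. For a lattice polytope $Q\subset N_\RR$ put
\[
\eta_Q(m):=-\min\pair{m}{Q},\qquad
\eta_Q(m,m'):=\eta_Q(m)+\eta_Q(m')-\eta_Q(m+m')\in\NN .
\]
We write $\eta_h$ for $\eta_{\Newt h}$. Let $f\neq0$ have Newton polytope $P$, and set $\eta:=\eta_P$. For $R\in M$ we denote by $f_{R,j}$ the sum of those terms of $f$ whose exponents satisfy $\pair Rn=j$.

\begin{definition}
An \emph{elementary mutation} of $f$ is a pair $(R,h)$ such that $R\in M$ is positive somewhere on $P$, the polynomial $h\in\CC[N\cap R^\perp]$ is irreducible, and $h^j$ divides $f_{R,j}$ for all $j>0$. Here $h$ is taken up to units, and $R$ need not be primitive. The number of elementary mutations is denoted by $\mu(f)$.
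\end{definition}

If $R$ is primitive and positive somewhere on $P$, let $H_R(f)=\prod h^{k_h}$ be the largest $H\in\CC[N\cap R^\perp]$ with $H^j\mid f_{R,j}$ for all $j>0$. The elementary mutations on the ray of $R$ are the pairs $(kR,h)$ with $1\le k\le k_h$. Their number is the number of irreducible factors of $H_R(f)$, counted with multiplicity.

\subsection{The main result}
Let $(R_i,h_i)_{i\in I}$ be a finite set of elementary mutations of $f$. We introduce parameters $t_i$ of weight $R_i$ and write $R_\beta=\sum\beta_iR_i$ for $\beta\in\NN^I$.

\begin{theorem}\label{thm-main}
There are rational numbers $c^\beta_{m,m'}$, with $c^0_{m,m'}=1$, such that
\[
\vartheta_m\,\vartheta_{m'}=\sum_{\beta\in\NN^I}c^\beta_{m,m'}\,t^\beta\,\vartheta_{m+m'-R_\beta}
\]
is a commutative and associative product, with unit $\vartheta_0$, on the completed free $\CC[[t_i:i\in I]]$-module with basis $(\vartheta_m)_{m\in M}$. They do not change when $I$ is enlarged, and they have the following properties.
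\begin{enumerate}
\item If $c^\beta_{m,m'}\ne0$, then $\eta(m+m'-R_\beta)\le\eta(m)+\eta(m')$.
\item Let $R$ be primitive and set $t_i=0$ whenever $R_i\notin\NN R$. Then $z:=\vartheta_R$ satisfies $z\vartheta_m=\vartheta_{m+R}$, and
\begin{equation}\label{eq-ray}
\vartheta_m\vartheta_{m'}=\vartheta_{m+m'}\prod_hG_h^{\,\eta_h(m,m')}
\qquad\text{with}\qquad G_h=1+\sum_kt_{(kR,h)}\,z^{-k}.
\end{equation}
\end{enumerate}
\end{theorem}

Formula \eqref{eq-ray} is the homogeneous deformation belonging to the Minkowski summands $\Newt h$. It also determines the Kodaira--Spencer class of each $t_i$. Property (i) gives at once the following.

\begin{corollary}
Assume that $0\notin P$, and let $\sigma=\RR_{\ge0}P$. The $\vartheta_m$ with $m\in\sigma^\vee$ span a subalgebra, and those with $m$ in the interior of $\sigma^\vee$ span an ideal in it. This is a flat, $T$-equivariant formal deformation of $\Spec\CC[\sigma^\vee\cap M]$ and of its toric boundary over $\CC[[t_i:i\in I]]$.
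\end{corollary}

The cone $\sigma$ need not be Gorenstein. The Gorenstein cone over a lattice polytope $\Newt f$ is obtained by multiplying $f$ with a new variable. If $\mu(f)=\infty$, one passes to the limit over all finite $I$.

\subsection{The Fano setup}\label{ssec-fano}
Let $P$ be a Fano polytope, that is, $0$ is an interior point and the vertices are primitive. Its spanning fan defines a toric Fano variety $X_P$.

\begin{definition}\label{def-deformation}
Let $A$ be a complete local Noetherian $\CC$-algebra with residue field $\CC$. A \emph{deformation} over $A$ is an $A$-algebra $C$ with an exhaustive multiplicative filtration $A=F_0\subset F_1\subset\cdots$ whose quotients $F_k/F_{k-1}$ are finite and free. It comes with an isomorphism $C/\fm_AC\cong\CC[M]$ under which $F_k$ maps onto the span of the $\chi^m$ with $\eta(m)\le k$.
\end{definition}

Equivalently, $B=\bigoplus F_k\zeta^k$ is a graded flat deformation of the anticanonical ring of $X_P$, and $\zeta$ lifts the equation of the boundary $\partial X_P$. The ring $B$ is Gorenstein over $A$ with canonical module $B(-1)$. Since the vertices are primitive, the grading defines an action which is free in codimension one on each fibre. Hence $\Proj B$ is a $\QQ$-Gorenstein family of Fano varieties, with anticanonical divisor $[\zeta=0]$.

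The tangent space of this deformation functor has finite dimension. So there is a miniversal deformation, and we denote the spectrum of its base ring by $\cM$. By \cite{Rim} it can be chosen $T$-equivariant. Every equivariant deformation is then an equivariant pullback of it. By Theorem~\ref{thm-main}, a polynomial $f$ with $\Newt f=P$ gives such a deformation: let $F_k$ be spanned by the $\vartheta_m$ with $\eta(m)\le k$.

\begin{definition}\label{def-maximal}
A Laurent polynomial is \emph{normalised} if its coefficients lie in $\NN$ and equal $1$ at the vertices. Let $f$ and $g$ have Newton polytope $P$. We write $f\preceq g$ if $g$ is normalised and the following holds for each primitive $R$. If $H_R(f)=h_1\cdots h_r$ with irreducible $h_a$, then there are normalised $h'_a$ with $\Newt h'_a=\Newt h_a$ whose product divides $H_R(g)$. This implies $\mu(f)\le\mu(g)$.
\begin{enumerate}
\item $f$ is \emph{maximally mutable} if $f\preceq g$ implies $\mu(f)=\mu(g)$.
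\item $f$ is \emph{rigid} if it is normalised, has constant term zero, and $f\preceq g$ implies $g-f\in\CC$.
\end{enumerate}
\end{definition}

The constant term has no influence on mutations, so rigid polynomials are maximally mutable.

\begin{theorem}\label{thm-fano}
Let $P$ be a Fano polytope of any dimension, and let $f$ run through the Laurent polynomials with Newton polytope $P$.
\begin{enumerate}
\item The number $\mu(f)$ is finite. The family given by all elementary mutations of $f$ has a finite classifying map to $\cM$. Its image $\cM_f$ is thus irreducible of dimension $\mu(f)$.
\item Each irreducible component $Z$ of $\cM$ determines a normalised polynomial $f_Z$ with Newton polytope $P$. It satisfies $\dim Z\le\mu(f_Z)$, and $f\preceq f_Z$ whenever $\cM_f\subseteq Z$. In particular,
\[
\dim\cM=\max_f\mu(f).
\]
\item If $f$ is maximally mutable, then $\cM_f$ is an irreducible component of $\cM$.
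\item If $f$ is rigid, then the geometric generic fibre over $Z=\cM_f$ is a Fano variety with terminal singularities. Moreover $f_Z-f$ is constant, so distinct rigid polynomials give distinct components.
\end{enumerate}
\end{theorem}

\begin{example}
Let $f=(1+x_1+x_2+x_3)^4/(x_1x_2x_3)-24$. Then $X_P$ is the quartic $[y_0y_1y_2y_3=\zeta^4]\subset\mathbb P^4$. The facets of $P$ lie in hyperplanes $[R_i=1]$. Each facet contributes four elementary mutations, in the degrees $R_i,\dots,4R_i$. Each edge contributes six, in the degrees $aR_i+bR_j$ with $a,b\ge1$ and $a+b\le4$. So $\mu(f)=16+36=52$. The facets alone show that $f$ is rigid.

On the other side, quartics depend on $69$ parameters. The coordinate changes fixing $\zeta$ form a group of dimension $20$, and the stabiliser of $X_P$ has dimension $3$. So indeed $\dim\cM=69-17=52$.
\end{example}

\begin{remark}\label{rem-CKPT}
In \cite{CKPT}, maximality and rigidity are defined through the graph of Newton polytopes of all iterated mutations. Definition~\ref{def-maximal} also remembers only Newton polytopes, but it looks at a single step. We do not claim that the definitions agree.

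The authors of \cite{CKPT} consider a one-step condition too, in which the factors are kept fixed. For (iv) one has to let them vary. Indeed, for each $c\in\NN$ the polynomial $x_3(x_1+x_2+(x_1x_2)^{-1}+c)+x_3^{-1}$ is determined by its factors. But $X_P=\mathbb P(1,1,1,3)$ has a rigid singularity which is not terminal.
\end{remark}

\section{Counting discs in the torus}\label{sec-discs}

In this section $f$ plays no role. We only use that $h_i\in\CC[N\cap R_i^\perp]$ is irreducible.

\subsection{The incidence variety}
For $\lambda\in\CC^*$ and $m\in M$, let $\lambda^m\in T^\vee$ be the point where $x^n=\lambda^{\pair mn}$. For real $\lambda>0$ this makes sense for all $m\in M_\RR$. Let $\Log:T^\vee\to M_\RR$ be the homomorphism with $\Log\lambda^m=m\log|\lambda|$.

Let $J$ be a finite set with a map to $I$. Each $j\in J$ then has a pair $(R_j,h_j)$, and we put $R_J=\sum_jR_j$. We also fix \emph{inputs} $(q_a,m_a)$ for $a=1,\dots,r$, with distinct $q_a\in\CC$ and with $m_a\in M$. We want to count maps
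\begin{equation}\label{eq-phi}
\varphi(s)=g(s)\prod_a(s-q_a)^{m_a}\prod_{j\in J}(s-p_j)^{-R_j},
\end{equation}
where $g$ is holomorphic with values in $T^\vee$, such that $h_j\circ\varphi$ vanishes at $p_j$. To deal with colliding points, consider
\[
\cY_J:=\Big\{(p,g)\;:\;p\in\CC^J,\ g\in\operatorname{Hom}\big(N,(\CC[s]/{\textstyle\prod_j}(s-p_j))^\times\big)\Big\}.
\]
In coordinates, $g$ is a $d$-tuple of polynomials of degree less than $|J|$ which do not vanish at any $p_j$. So $\cY_J$ is open in an affine space, and the values $g(p_j)\in T^\vee$ are continuous functions on it.

Where the $p_j$ differ from each other and from the $q_a$, we may use $p$ and
\[
\varphi_j:=g(p_j)\prod_a(p_j-q_a)^{m_a}\prod_{l\ne j}(p_j-p_l)^{-R_l}\in T^\vee\qquad(j\in J)
\]
as coordinates. On this open set the equations $h_j(\varphi_j)=0$ define a subvariety $\cZ^\circ$ of codimension $|J|$. Let $\cZ\subset\cY_J$ be its closure. It has a fundamental class in $H^{2|J|}(\cY_J,\cY_J\setminus\cZ)$, see \cite[Chapter 19]{Ful}.

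Let $\gamma$ be a continuous section of $\cY_J$ over an open set $U\subseteq\CC^J$ whose \emph{support} $\gamma^{-1}(\cZ)$ is compact. Pulling back the class and integrating over $U$ gives an integer $\gamma\cdot\cZ$. It is additive over the pieces of the support, multiplicative in products, and invariant under homotopies with compact support. For a transversal holomorphic section it counts the intersection points. For $J=\emptyset$ it equals $1$.

A holomorphic map $g$ with values in $T^\vee$ defines a section, by reduction modulo $\prod(s-p_j)$. We write $\gamma_u$ for the section given by a constant $u\in T^\vee$.

\subsection{Locating the solutions}
The next lemma says that a cluster of points $p_j$ without an input forces the map to stay near a rational hyperplane of $M_\RR$.

\begin{lemma}\label{lem-cluster}
Let $J\ne\emptyset$. Consider a sequence of data consisting of distinct points $p_j\in\CC$, elements $u_j\in T^\vee$, and $y\in M_\RR$. Assume for all $j\in J$ that $\Log u_j-y$ is bounded and that
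\[
h_j\Big(u_j\prod_{l\ne j}(p_j-p_l)^{-R_l}\Big)=0.
\]
Then there is an $n\in N\setminus\{0\}$ with $\pair{R_J}n=0$ such that $\pair yn$ is bounded along a subsequence.
\end{lemma}

\begin{proof}
We use induction on $|J|$, passing to subsequences freely. If $J=\{j\}$, then the two largest terms of $h_j(u_j)=0$ have comparable size. Take for $n$ the difference of their exponents.

If $|J|\ge2$, put $\delta=\max|p_j-p_l|$. We may assume that all ratios $|p_j-p_l|/\delta$ converge. Call $j$ and $l$ equivalent if the limit is zero. This splits $J$ into at least two classes $J_b$. For $j\in J_b$, absorb the factors with $l\notin J_b$ into $u_j$. Then $J_b$ satisfies the hypothesis, with $y-(R_J-R_{J_b})\log\delta$ in place of $y$. We obtain $n_b\neq0$ such that
\[
\pair{R_{J_b}}{n_b}=0\qquad\text{and}\qquad\pair{y-R_J\log\delta}{n_b}\ \text{ is bounded.}
\]
If $\pair{R_J}{n_1}=0$, take $n=n_1$. Otherwise $\pair{R_{J_b}}{n_1}\ne0$ for some $b$. Then $n_b$ is not parallel to $n_1$, and $n=\pair{R_J}{n_1}n_b-\pair{R_J}{n_b}n_1$ works.
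\end{proof}

We call $\xi\in M_\RR$ \emph{generic} if $\pair\xi n\ne0$ for all $n\in N\setminus\{0\}$.

\begin{lemma}\label{lem-local}
Let $\xi$ be generic, $K\subset T^\vee$ compact, and $\rho>0$. Assume either that $p$ is restricted to a fixed bounded set, or that $\sum m_a=R_J$. Then the following holds for all sufficiently small $\tau>0$. If $(p,g)\in\cZ$ and all $g(p_j)$ lie in $\tau^\xi K$, then each $p_j$ has distance less than $\rho$ from some $q_a$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\tau\to0$. After enlarging $K$ and shrinking $\rho$, we may perturb them into $\cZ^\circ$.

If $p$ stays bounded, we may assume that it converges. Let $J'\ne\emptyset$ collect the $p_j$ which tend to one given point different from all $q_a$. Lemma~\ref{lem-cluster} applies to $J'$ with $y=\xi\log\tau$.

Otherwise we may assume that $\delta=\max|p_j|\to\infty$ and that $p/\delta$ converges. Let $J'\neq\emptyset$ collect the $p_j$ for which $p_j/\delta$ has one given nonzero limit. Their distances to all other $p_l$ and to the $q_a$ are comparable to $\delta$. Since $\sum m_a=R_J$, Lemma~\ref{lem-cluster} applies to $J'$ with $y=\xi\log\tau+R_{J'}\log\delta$.

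In both cases $\pair\xi n\log\tau$ is bounded along a subsequence for some $n\ne0$. This contradicts the genericity of $\xi$.
\end{proof}

\subsection{Theta functions}
Fix a generic $\xi$ and the single input $(0,m)$. Let $J$ contain $\beta_i$ elements over $i\in I$. For small $\tau$ we define
\[
N_\xi(m,\beta)=N_\xi(m,J):=\gamma_{\tau^\xi}\cdot\cZ,\qquad\text{taken over }\{|p_j|<1\}.
\]
By Lemma~\ref{lem-local} the support shrinks to the origin as $\tau\to0$. So this number is defined, and it depends neither on $\tau$ nor on the radius of the polydisc. We may also multiply $\tau^\xi$ by any element of a fixed compact connected neighbourhood of $1$.

\begin{definition}
$\displaystyle\vartheta^\xi_m:=\sum_{\beta\in\NN^I}N_\xi(m,\beta)\,\frac{t^\beta}{\beta!}\,\chi^{m-R_\beta}\ \in\ \CC[M][[t_i:i\in I]]$.
\end{definition}

We have $\vartheta_m^\xi\equiv\chi^m$ modulo the $t_i$. An input with $m=0$ does not change $\cZ$. So Lemma~\ref{lem-local}, applied without inputs, gives $\vartheta^\xi_0=1$.

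\begin{example}
Let $R_1,R_2$ be the standard basis of $M=\ZZ^2$, and let $h_1=1+x_2$ and $h_2=1+x_1$. For $m=R_1$, $J=\{1,2\}$ and $g=u$, the equations are $p_2-p_1=u_2$ and $u_1p_2=-u_2$. So $\vartheta^\xi_{R_1}$ contains the term $t_1t_2\chi^{-R_2}$ exactly if $\xi_2>\max(0,\xi_1)$. This is the familiar scattering of two walls.
\end{example}

\section{The algebra of theta functions}\label{sec-theta}

\subsection{Comparing constant terms}
Let $\CT$ denote the coefficient of $\chi^0$.

\begin{proposition}\label{prop-CT}
The series $\CT(\vartheta^\xi_{m_1}\cdots\vartheta^\xi_{m_r})$ does not depend on $\xi$.
\end{proposition}

\begin{proof}
Choose distinct points $q_1,\dots,q_r$. Let $J$ have type $\beta$ with $R_J=\sum m_a$. The coefficient of $t^\beta/\beta!$ in the constant term is
\begin{equation}\label{eq-sum}
\sum_{J=J_1\sqcup\dots\sqcup J_r}\ \prod_aN_\xi(m_a,J_a).
\end{equation}
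We show that it equals $\gamma_u\cdot\cZ$, taken over all of $\CC^J$, for general $u$.

\emph{Step 1: the global number.}
Let $V=\{(u,p):\gamma_u(p)\in\cZ\}$, and let $\overline V$ be its closure in $T^\vee\times(\mathbb P^1)^J$. The image $\Sigma\subseteq T^\vee$ of $\overline V\setminus V$ is Zariski closed. By Lemma~\ref{lem-local}, for small $\tau$ the set $V$ is bounded over a neighbourhood of $\tau^\xi$. Hence $\tau^\xi\notin\Sigma$. In particular $T^\vee\setminus\Sigma$ is nonempty and connected. Since $V$ is proper over it, $\gamma_u\cdot\cZ$ is constant there. This constant does not involve $\xi$.

\emph{Step 2: splitting it.}
Take $u=\tau^\xi$. Let $U_a$ be discs of radius $\rho$ around the $q_a$, with disjoint closures. By Lemma~\ref{lem-local}, the support of $\gamma_u$ lies in the disjoint union of the polydiscs $U=\prod_aU_a^{J_a}$, one for each partition of $J$. For $p\in U$ and $s\in U_a$ put
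\[
\Gamma_a(p,s):=\prod_{b\ne a}(s-q_b)^{m_b}\prod_{l\notin J_a}(s-p_l)^{-R_l}.
\]
By the Chinese remainder theorem, $g\mapsto(g\Gamma_a)_a$ is an isomorphism $\cY_J\to\prod_a\cY_{J_a}$ over $U$. It maps $\cZ^\circ$ onto the product of the varieties $\cZ_a^\circ$ belonging to $J_a$ and the single input $(q_a,m_a)$. Hence it maps $\cZ$ onto $\prod\cZ_a$.

The section $\gamma_u$ becomes the section given by $(u\Gamma_a)_a$. Each $\Gamma_a$ has a bounded logarithm on $U\times U_a$. Consider the homotopy $(u\exp(\lambda\log\Gamma_a))_a$ for $0\le\lambda\le1$. By Lemma~\ref{lem-local}, its support stays in the polydisc of radius $\rho/2$ if $\tau$ is small. At $\lambda=0$ we have a product of constant sections. So $U$ contributes $\prod_aN_\xi(m_a,J_a)$, and we obtain \eqref{eq-sum}.
\end{proof}

Let $A$ be the quotient of $\CC[[t_i]]$ by a power of its maximal ideal $\fm$. For each generic $\xi$, the $\vartheta_m^\xi$ form an $A$-basis of $A[M]$.

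\begin{corollary}\label{cor-iso}
The $A$-linear map $\Theta:\vartheta_m^\xi\mapsto\vartheta_m^{\xi'}$ is a ring automorphism of $A[M]$.
\end{corollary}

\begin{proof}
Let $a,b,c\in A[M]$. Proposition~\ref{prop-CT} for $r=3$ and for $r=2$ gives
\[
\CT\big(\Theta(a)\Theta(b)\Theta(c)\big)=\CT(abc)=\CT\big(\Theta(ab)\Theta(c)\big).
\]
Letting $\Theta(c)$ run through the monomials, we find $\Theta(a)\Theta(b)=\Theta(ab)$.
\end{proof}

\subsection{Using the Laurent polynomial}
The next statement is the only place where we need that all $(R_i,h_i)$ are mutations of the same $f$.

\begin{proposition}\label{prop-convex}
Let $v$ be the vertex of $P$ at which $\xi$ is minimal. If $N_\xi(m,J)\neq0$, then $\pair{m-R_J}v\ge-\eta(m)$.
\end{proposition}

\begin{proof}
We may assume that $J\neq\emptyset$. For small $\tau$, the section $\gamma_{\tau^\xi}$ meets $\cZ$ at a point with all $|p_j|<\frac12$. Choose $(p,g)\in\cZ^\circ$ very close to it. The polynomials $g$ are then close to the constant $\tau^\xi$ on the closed unit disc. Let $\varphi$ be the map \eqref{eq-phi}.

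Near $p_j$ write $\varphi=(s-p_j)^{-R_j}\psi$. Then $\psi$ is holomorphic with values in $T^\vee$, and $h_j(\psi(p_j))=0$. We have
\[
f\circ\varphi=\sum_k(s-p_j)^{-k}\,f_{R_j,k}\circ\psi .
\]
Since $h_j^k$ divides $f_{R_j,k}$ for $k>0$, there is no pole at $p_j$. At $0$ the order of $f\circ\varphi$ is at least $-\eta(m)$.

On the unit circle $\Log\varphi-\xi\log\tau$ is bounded independently of $\tau$. So the term of $f$ at $v$ dominates there, and $f\circ\varphi$ has winding number $\pair{m-R_J}v$. The claim follows from the argument principle.
\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm-main}}
Put $\vartheta_m=\vartheta_m^\xi$, and define $c^\beta_{m,m'}$ by expanding products in this basis. The expansion has the stated form because $\vartheta_m$ is homogeneous of weight $m$. The coefficients are rational and compatible with enlarging $I$. By Corollary~\ref{cor-iso} they do not depend on $\xi$.

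\emph{Property (i).}
For each vertex $v$ choose a generic $\xi_v$ which is minimal at $v$. Let $\Theta_v$ be the automorphism $\vartheta_m\mapsto\vartheta_m^{\xi_v}$ of $A[M]$. For $k\in\ZZ$ put
\[
F_k:=\{b\in A[M]\;:\;\pair mv\ge-k\text{ for all vertices $v$ and all exponents $m$ of }\Theta_v(b)\}.
\]
Clearly $F_kF_{k'}\subseteq F_{k+k'}$. By Proposition~\ref{prop-convex} we have $\vartheta_m\in F_{\eta(m)}$. It remains to see that $F_k$ contains no nonzero element $b=\sum b_m\vartheta_m$ in which only $m$ with $\eta(m)>k$ occur.

Let $l$ be maximal such that all $b_m\in\fm^l$. Choose $m_0$ with $b_{m_0}\notin\fm^{l+1}$, and a vertex $v$ with $\pair{m_0}v<-k$. Modulo $\fm^{l+1}$ we have $\Theta_v(b)\equiv\sum b_m\chi^m$. So $m_0$ is an exponent of $\Theta_v(b)$, and $b\notin F_k$.

\emph{Property (ii).}
If all $R_j$ are multiples of $R$, the equations of $\cZ^\circ$ reduce to $h_j(g(p_j)p_j^m)=0$. Take $u$ general near $\tau^\xi$. By Kleiman's transversality theorem, the polynomials $s^{\eta_h(m)}h(us^m)$ have simple, nonzero roots, and no two of them share a root. Let $v_h$ be the vertex of $\Newt h$ at which $\xi$ is minimal. By the argument principle, the number of roots in the unit disc is
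\[
\nu_h(m)=\pair m{v_h}+\eta_h(m).
\]
Simple roots do not split under small perturbations of $g$. Hence $\gamma_u$ meets $\cZ$ only inside $\cZ^\circ$. The intersection points are transversal, and they correspond to the injective choices of a root $p_j$ belonging to $h_j$ for each $j$. The multinomial theorem now gives
\[
\vartheta_m=\chi^m\prod_h\Big(1+\sum_kt_{(kR,h)}\chi^{-kR}\Big)^{\nu_h(m)}.
\]
Since $\nu_h(m+R)=\nu_h(m)$, and since $\nu_h-\eta_h$ is linear, this proves (ii).\qed

\section{Homogeneous deformations}\label{sec-homogeneous}

From now on $P$ is a Fano polytope. We show that over a reduced base all deformations along one ray look like \eqref{eq-ray}. For affine toric varieties, Minkowski decompositions are recovered from the multiplication in \cite{Fil2}. We need the version for the pair $(X_P,\partial X_P)$, and we give a direct proof.

\subsection{Recovering the summands}
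Let $R$ be primitive, and complete it to a basis $m_1=R,m_2,\dots,m_d$ of $M$. Let $\Lambda=\bigoplus_{j\ge0}\Lambda_j$ be a finitely generated graded domain with $\Lambda_0=\CC$, where $\Lambda_j$ has weight $jR$. Let $C$ be an $M$-graded deformation over $\Lambda$. Such a $C$ is obtained from an equivariant deformation over the completion of $\Lambda$ by taking the sum of the weight spaces.

\begin{lemma}\label{lem-summands}
The algebra $C$ has a canonical $\Lambda$-basis of homogeneous lifts $\theta_m$ of the $\chi^m$, and $z=\theta_R$ satisfies $z\theta_m=\theta_{m+R}$. Put $y_i=\theta_{m_i}$. After a finite graded extension of $\Lambda$, there are finitely many distinct nonzero $\alpha\in\Lambda_1$, and lattice polytopes $Q_\alpha\subset R^\perp$ of positive dimension, such that
\begin{equation}\label{eq-theta}
\theta_m=y^m\prod_\alpha(1-\alpha/z)^{\eta_{Q_\alpha}(m)}.
\end{equation}
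\end{lemma}

\begin{proof}
Homogeneous lifts $b_m\in F_{\eta(m)}$ of the $\chi^m$ form a basis adapted to the filtration. Let $\Gamma$ be the set of $m\in M$ which attain their minimum on $P$ at a vertex where $R$ is maximal. For $m\in\Gamma$ and $j>0$ we have $\eta(m-jR)=\eta(m)+j\eta(-R)>\eta(m)$. So $b_m$ is unique for $m\in\Gamma$. It follows that $b_{m-R}=b_mb_{-R}$ and $b_{km}=b_m^k$ for such $m$ and $k\in\NN$.

By homogeneity, $b_Rb_{-R}=1+\sum_{j\ge1}\lambda_jb_{-R}^j$ with $\lambda_j\in\Lambda_j$. Hence $b_{-R}$ is a unit. Put $z=b_{-R}^{-1}$ and $\theta_m=z^lb_{m-lR}$, where $l$ is so large that $m-lR\in\Gamma$. Multiplying by $z^{-l}$ shows that each element of weight $m$ is uniquely of the form $\sum_{j\geq0}\lambda_j\theta_{m-jR}$. So the $\theta_m$ form a basis, and
\[
\theta_m\theta_{m'}\in\Big(1+\sum_{j\ge1}\Lambda_jz^{-j}\Big)\theta_{m+m'},\qquad\theta_{km}=\theta_m^k.
\]
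Thus $C$ is a domain. Over an algebraic closure of $\operatorname{Frac}\Lambda$ we can write $\theta_m=y^m\prod_\alpha(1-\alpha/z)^{\eta_\alpha(m)}$. Each $\eta_\alpha:M/\ZZ R\to\ZZ$ is subadditive and positively homogeneous.

The algebra $C$ is generated by finitely many $\theta_e$, with $e\in E$. Therefore
\[
\eta_\alpha(m)=\min\Big\{\sum_ek_e\,\eta_\alpha(e)\;:\;k\in\NN^E,\ \sum_ek_ee\equiv m\bmod R\Big\}.
\]
So only finitely many $\eta_\alpha$ are nonzero. The corresponding $\alpha$ are roots of monic homogeneous polynomials, hence lie in degree one of a finite graded extension. By homogeneity, the minimum can also be taken over $k\in\QQ_{\ge0}^E$. Linear programming duality gives $\eta_\alpha=\eta_{Q_\alpha}$ for a rational polytope $Q_\alpha\subset R^\perp$. It is a lattice polytope because $\eta_\alpha$ is integral. It is not a point because $\eta_\alpha\neq0$ vanishes on a basis.
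\end{proof}

\subsection{Recovering the filtration}
If $\Lambda=\CC[t]$ with $t\in\Lambda_1$, we call $C$ a \emph{homogeneous curve} along $R$, and the $Q_\alpha$ its \emph{summands}.

\begin{lemma}\label{lem-filtration}
For a homogeneous curve, $F_k$ is spanned by the $\theta_m$ with $\eta(m)\le k$. So the curve is determined by the pairs $(\alpha,Q_\alpha)$, and it is trivial if there are none.
\end{lemma}

\begin{proof}
The ring $B$ is normal and Gorenstein, since $B/tB$ is. We claim that
\[
\Omega=d\log y_1\wedge\dots\wedge d\log y_d\wedge d\log\zeta
\]
generates $\omega_{B/\CC[t]}$ on $B[\zeta^{-1}]=C[\zeta^{\pm1}]$. It suffices to check this in codimension one, and it is clear where all $z-\alpha$ are invertible. Near $z=\alpha$ and $t\ne0$, equation \eqref{eq-theta} describes the Gorenstein toric variety of the cone over $Q_\alpha$, with coordinates $z-\alpha,y_2,\dots,y_d$. There $\Omega$ is $(z-\alpha)/z$ times the invariant form, so it is a generator.

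A homogeneous generator of $\omega_{B/\CC[t]}$ has the weight of $\zeta$, as one sees at $t=0$. The elements of weight zero in $C$ form the ring $\CC[t/z]$, whose units are constant. So $\zeta\Omega$ is a generator.

Thus $\Omega$ has a pole along each component of $[\zeta=0]$, and none of these lies over $t=0$. A divisor along which the invariant form of a torus has a pole is toric. So these components define valuations which are monomial in $y$ and $\zeta$ over $\CC(t)$. By \eqref{eq-theta}, the value of such a valuation on $\sum\lambda_m\theta_m$ is the minimum of its values on the terms. Hence $F_k$ is spanned by a subset of the $\theta_m$. Reduction modulo $t$ shows which subset it is.
\end{proof}

\section{The potential of a deformation}\label{sec-potential}

Let $C$ be a deformation over a domain $A$ as in Definition~\ref{def-deformation}. Let $\fa\subseteq B_+$ be a homogeneous ideal defining the non-smooth locus of $\Proj B\to\Spec A$. Under base change we use the extension of $\fa$.

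\subsection{Multiplicities of loops}
A \emph{loop} with values in an $A$-algebra $\Lambda$ is an $A$-algebra map $\psi:B\to\Lambda[[s]]$ with $\psi(\zeta)=s$. Equivalently, it is a map $C\to\Lambda((s))$ sending $F_k$ into $s^{-k}\Lambda[[s]]$. Loops are represented by an affine scheme over $A$.

Let $m_1,\dots,m_d$ be a basis of $M$. Let $e_i=\sum_{l\geq0}e_{il}s^l$ have indeterminate coefficients, and put $\kappa=\CC(e_{il})$. For $n\in P\cap N$, the rule $\chi^{m_i}\mapsto s^{\pair{m_i}n}e_i$ defines the generic loop $\psi_n$ of order $n$ in the special fibre. As a point of the scheme of loops it does not depend on the basis. Let $\cO_n$ be the completed local ring at this point.

This ring has an explicit presentation. Choose lifts $y_i\in F_{k_i}$ of $\chi^{m_i}$. Modulo any power of $\fm_A$, the algebra $C$ is the ring of Laurent polynomials in the $y_i$. So each $b\in C$ is an $\fm_A$-adically convergent Laurent series $b(y)$. By Weierstrass preparation, an infinitesimal deformation of $\psi_n$ has a unique expression
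\begin{equation}\label{eq-weierstrass}
y_i(s)=s^{-k_i}\,\pi_i(s)\,e_i(s).
\end{equation}
Here $\pi_i$ is a distinguished polynomial of degree $k_i+\pair{m_i}n$. The coefficients of the units $e_i$ generate a coefficient field, which we identify with $\kappa$. Writing $A_\kappa=A\,\widehat\otimes_\CC\,\kappa$, we obtain
\begin{equation}\label{eq-presentation}
\cO_n=A_\kappa[[\pi]]\Big/\Big(\text{coefficients of negative powers of $s$ in }s^kb(y(s)),\ b\in F_k,\ k\ge0\Big),
\end{equation}
where $\pi$ stands for the lower coefficients of the $\pi_i$. This presentation commutes with base change.

The ring $A_\kappa$ is a domain. Indeed, resolution of singularities gives a local embedding of $A$ into a power series ring over $\CC$. Expanding in a $\CC$-basis of $\kappa$ shows that it remains injective after $\widehat\otimes\,\kappa$.

\begin{lemma}
The algebra $\cO_n$ is finite over $A_\kappa$.
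\end{lemma}

\begin{proof}
Modulo $\fm_A$, the equations in \eqref{eq-presentation} are polynomial divisibility conditions on monic polynomials $\pi_i$. At a geometric point they imply that $y_i(s)^{-1}$ has no pole outside $0$. So each $\pi_i$ is a power of $s$. Hence $\cO_n/\fm_A\cO_n$ is Artinian.
\end{proof}

Let $\psi$ be the universal loop over $\cO_n$. The module $\cO_n[[s]]/(\psi(\fa))$ is finite over $\cO_n$ because $\psi_n(\fa)\ne0$. Let $\fJ$ be its zeroth Fitting ideal. It vanishes at those loops which, viewed as discs, meet the zero set of $\fa$.

\begin{definition}
Let $c_n$ be the rank of $\cO_n$ over $A_\kappa$. Let $c_n^\circ=c_n-\rank(\cO_n/\fJ^l)$, for any $l\ge c_n$, be the length of the part of the generic fibre on which $\fJ$ is the unit ideal, measured over $\operatorname{Frac}A_\kappa$. The \emph{potential} and the \emph{smooth potential} of $C$ are
\[
f_A:=\sum_{n\in P\cap N}c_n\,x^n\qquad\text{and}\qquad f_A^\circ:=\sum_{n\in P\cap N}c_n^\circ\,x^n.
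\]
\end{definition}

These ranks are determined by the lengths modulo the powers of $\fm_A$. So they do not depend on the $y_i$.

\begin{lemma}\label{lem-potential}
Both potentials are normalised with Newton polytope $P$. There is a nonzero $a\in A$ such that they are preserved by every local map $A\to A'$ to a domain as in Definition~\ref{def-deformation} which does not kill $a$.
\end{lemma}

\begin{proof}
For a vertex $v$, choose the $m_i$ in the normal cone of $v$, and take $k_i=\eta(m_i)$. Then all $\pi_i$ equal $1$. Modulo powers of $\fm_A$, inverting the elements $y_i\zeta^{k_i}$ turns $B$ into the ring $A[(y_i\zeta^{k_i})^{\pm1},\zeta]$. So \eqref{eq-presentation} has no equations, and $\cO_v=A_\kappa$. The loop $\psi_v$ is centred at the generic point of a divisor of $X_P$, so $\fJ=(1)$.

The finitely many modules whose ranks we need become free after inverting one nonzero element of $A_\kappa$. Expand it in a $\CC$-basis of $\kappa$, and let $a$ be a nonzero coefficient.
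\end{proof}

\begin{example}
Along an edge of length two, the cone over $X_P$ looks like $w_1w_2=\zeta^2$. Deform it to $w_1w_2=\zeta^2-t$. The loops belonging to the midpoint are the factorisations of $s^2-t$ into two monic linear factors. So the coefficients along the edge are $1,2,1$. For the trivial deformation they are $1,2,1$ in $f_A$, but $1,0,1$ in $f^\circ_A$.
\end{example}

\subsection{Recovering the mutations}

\begin{proposition}\label{prop-mutable}
Assume that a local map $A\to\CC[[t]]$ induces the completion of a homogeneous curve along $R$ with summands $Q_\alpha$. Then there are normalised polynomials $h_\alpha$ with $\Newt h_\alpha=Q_\alpha$ whose product divides $H_R(f_A)$. The same holds for $f_A^\circ$, with possibly different $h_\alpha$.
\end{proposition}

\begin{proof}
\emph{Step 1: reducing to a surface.}
After replacing $t$ by a power, the curve lifts to a resolution of $\Spec A$. Perturb the lift by $\epsilon$ times a general constant vector in local coordinates. This gives a map $A\to\CC[[t,\epsilon]]$ which does not kill the element $a$ of Lemma~\ref{lem-potential}. So we may assume that $A=\CC[[t,\epsilon]]$ and that \eqref{eq-theta} holds at $\epsilon=0$, with distinct nonzero $\alpha\in t\CC[t]$. As $z=y_1,y_2,\dots,y_d$ we take lifts to $C$ of the elements from Lemma~\ref{lem-summands}.

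Let $K_0\subset K$ be algebraic closures of $\CC((t))\subset\kappa((t))$, and let $\mathbb D$ be the open unit disc of $K$. The finite $K[[\epsilon]]$-algebra $\cO_n\otimes_{A_\kappa}K[[\epsilon]]$ is a product of local algebras $\cO_\psi$, indexed by its $K$-points $\psi$. Thus $c_n=\sum_\psi\rank\cO_\psi$.

Put $\delta=\prod_iy_i\prod_\alpha(z-\alpha)$. By \eqref{eq-theta} and flatness, for every $k$ we have
\[
\big(C\otimes_AK_0[\epsilon]/\epsilon^k\big)[\delta^{-1}]=\big(K_0[\epsilon]/\epsilon^k\big)[y,\delta^{-1}].
\]
So, over a finite local $K[\epsilon]/\epsilon^k$-algebra, each $b(y(s))$ is a meromorphic function on $\mathbb D$. Its denominator is a power of $\delta(y(s))$. By Weierstrass division, the equations \eqref{eq-presentation} say exactly the following:
\begin{equation}\label{eq-nopoles}
\text{for $b\in F_l$, the function $s^lb(y(s))$ has no pole in $\mathbb D$.}
\end{equation}
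This is a collection of local conditions, at $0$ and at the zeros of $\delta(y(s))$.

\emph{Step 2: listing the points.}
Fix $j>0$, and consider the points $\psi$ for all $n$ with $\pair Rn=j$. Since $z$ is a unit at $\epsilon=0$, we have $z(s)=s^je_1(s)$. This function takes each value $\alpha$ at exactly $j$ points of $\mathbb D$, all of them simple. We call them the \emph{special points} over $\alpha$.

The product $\theta_{m_i}\theta_{-m_i}$ is a product of factors $1-\alpha/z$. So, outside $0$, the function $y_i(s)$ can vanish only at special points. For $p\in\mathbb D$ let $n_p\in N$ be given by $\pair{m_i}{n_p}=\ord_py_i$. By \eqref{eq-theta}, condition \eqref{eq-nopoles} at a special point over $\alpha$ means that $n_p\in Q_\alpha$. At $0$, the orders of the $\theta_m$ depend only on $n_0$, and so does the condition. Call $n_0$ \emph{admissible} if it holds.

Hence a point $\psi$ is the same as an admissible $n_0$ with $\pair R{n_0}=j$, together with a lattice point $n_p\in Q_\alpha$ for each special point $p$ over each $\alpha$. Its order is
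\[
n=n_0+\sum_{p\neq0}n_p.
\]
Every such choice occurs. Indeed, it defines $y(s)$ satisfying \eqref{eq-nopoles}, and reduction to the residue field of $K$ shows that $n\in P$.

\emph{Step 3: the local rings.}
The \emph{type} of the point $0$ is $n_0$. The type of a special point $p$ over $\alpha$ is $(\alpha,n_p)$. We attach a ring to each type. In the first case put $w_i=s^{k_i}y_i$. In the second case put $w_1=z-\alpha$ and $w_i=y_i$ for $i\ge2$, and let $s$ denote a local coordinate.

Substitute $w_i=\varpi_iu_i$. Here $u_i$ is a power series in $s$ with indeterminate coefficients $u$, and $\varpi_i$ is a monic polynomial whose degree is the order of $w_i$ prescribed by the type. In the second case we require $\varpi_1=s$. The local part of \eqref{eq-nopoles} defines a quotient $\cO_{\rm type}$ of $K_0(u)[[\epsilon,\varpi]]$. Modulo $(\epsilon^k)+(\varpi)^l$, it is given by finitely many equations. These are polynomials in finitely many of the $u$ and in the $u_i(0)^{-1}$. The same holds for the generators of the local Fitting ideal $\fJ_{\rm type}$ of $\fa$.

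Now fix $\psi$. In an infinitesimal deformation of $\psi$, each special point moves to a unique $\tilde p$ with $z(\tilde p)=\alpha$. We use $s-\tilde p$ as local coordinate. By Hensel's lemma, each $\pi_i$ factors into local polynomials $\varpi_{i,p}$. Their lower coefficients $\varpi$ form a new system of coordinates. By Step~1,
\[
\cO_\psi=K[[\epsilon,\varpi]]\big/\big(\text{local equations at all }p,\text{ with }u=u(\varpi)\big),
\]
where $u(\varpi)$ denotes the Taylor coefficients of the actual unit factors at all these points. The ideal $\fJ$ becomes the product of the local Fitting ideals.

We claim that the entries of $u^0:=u(0)$ are algebraically independent over $K_0$. The derivations $\partial/\partial e_{il}$ act on $\kappa((t))$ coefficientwise. They extend to $K$ and kill $K_0$. Their finite $K$-linear combinations vary $e_i$ by an arbitrary polynomial. If we vary $e_1$ by a polynomial vanishing at the special points, then these points do not move. By Hermite interpolation, any finitely many Taylor coefficients of the units $u_1$ can be varied independently in this way. Varying $e_i$ for $i\ge2$ does the same for the units $u_i$ and fixes the others. The claim follows from the Jacobian criterion.

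\emph{Step 4: the ranks multiply.}
Modulo $(\epsilon^k)+(\varpi)^l$, the local equations at all $p$ define a finite algebra $S$ over a localisation of $K_0[u]$, with finitely many variables $u$. By Step~3 and generic freeness, the completion of $S\otimes_{K_0}K$ along $u=u^0$ is free over $K[[u-u^0]]$. So it is a local Cohen--Macaulay ring. The systems of parameters $u-u^0$ and $u-u(\varpi)$ agree modulo nilpotents. Hence they have the same multiplicity, and therefore the same colength.

This says that, modulo $(\epsilon^k)+(\varpi)^l$, the ring $\cO_\psi$ has the same length as the tensor product over $K[[\epsilon]]$ of the rings $\cO_{{\rm type}(p)}$, with scalars extended to $K$. Taking $k=1$ and $l\to\infty$ shows that each $\cO_{{\rm type}(p)}$ is finite over $K_0(u)[[\epsilon]]$. Call its rank $c({\rm type}(p))$. Letting first $l$ and then $k$ tend to infinity gives
\[
\rank\cO_\psi=\prod_pc({\rm type}(p)).
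\]
The same comparison applies after dividing by a power of $\fJ$. A product of ideals is the unit ideal exactly where all factors are. So the ranks of the parts where the Fitting ideals are trivial multiply as well.

\emph{Step 5: the factorisation.}
Put $h_\alpha=\sum_{q\in Q_\alpha\cap N}c(\alpha,q)\,x^q$. Summing over all $\psi$, we find for each $j>0$ that
\[
(f_A)_{R,j}=\Big(\sum_{n_0}c(n_0)\,x^{n_0}\Big)\prod_\alpha h_\alpha^{\,j},
\]
where $n_0$ runs through the admissible vectors with $\pair R{n_0}=j$.

Let $j$ be the maximum of $R$ on $P$, attained on the face $P_j$. By Lemma~\ref{lem-potential}, the left side is normalised with Newton polytope $P_j$. In particular admissible vectors exist, so all $c(\alpha,q)$ are defined. By Step~2 we have $n_0+j\sum Q_\alpha\subseteq P_j$ for each of them. Cancellation in Minkowski sums now forces $\Newt h_\alpha=Q_\alpha$. The vertex coefficients of $h_\alpha$ are positive integers dividing $1$. The argument for $f_A^\circ$ is identical.
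\end{proof}

\section{The versal base revisited}\label{sec-versal}

\subsection{Compatible homogeneous deformations}

\begin{corollary}\label{cor-compatible}
Consider finitely many homogeneous curves, along arbitrary degrees. The following are equivalent.
\begin{enumerate}
\item They are all induced from one deformation over an integral base.
\item They are all induced from one deformation over a smooth base.
\item There is an $f$ with Newton polytope $P$ such that, for each curve, with degree $R$ and summands $Q_\alpha$, some product $\prod h_\alpha$ with $\Newt h_\alpha=Q_\alpha$ divides $H_R(f)$.
\end{enumerate}
Moreover, $f$ and the $h_\alpha$ can then be chosen normalised.
\end{corollary}

\begin{proof}
Proposition~\ref{prop-mutable} gives (i)$\Rightarrow$(iii) and the last statement, and (ii)$\Rightarrow$(i) is trivial. Assume (iii), and take the family of Theorem~\ref{thm-main}. For a given curve, specialise the parameters so that $G_h=\prod_\alpha(1-\alpha/z)^{\ord_hh_\alpha}$. By \eqref{eq-ray}, \eqref{eq-theta} and Lemma~\ref{lem-filtration}, this produces the curve.
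\end{proof}

\subsection{Counting dimensions}
The next inequality is due to Brion \cite{Bri} for attractive fixed points. Let $V$ be a finite-dimensional representation of $T$ without weight zero. For a ray $\rho\subset M_\RR$, let $V_\rho$ be the subspace on which all coordinates of weight outside $\rho$ vanish.

\begin{lemma}\label{lem-brion}
Every $T$-stable closed subscheme $Z$ of $\Spec\widehat\cO_{V,0}$ satisfies $\dim Z\le\sum_\rho\dim(Z\cap V_\rho)$.
\end{lemma}

\begin{proof}
Cut $Z$ with homogeneous systems of parameters for all the $Z\cap V_\rho$. This reduces us to the case where each $Z\cap V_\rho$ is supported at the origin. Suppose that $Z$ contains a nonconstant arc. Let $w(t)$ run through its nonzero coordinates, of weights $R_w$. The polyhedron
\[
\{n\in N_\RR\;:\;\pair{R_w}n\le\ord_tw(t)\text{ for all }w\}
\]
contains $0$ in its interior and is not all of $N_\RR$. Choose a rational $n$ in the relative interior of a facet. The limits of $t^{-\pair{R_w}n}w(t)$ at $t=0$ define a nonzero point of a single $V_\rho$. Evaluate an equation of $Z$ of weight $R$ on the arc, and take the coefficient of $t^{\pair Rn}$. This shows that the point lies on the cone $Z\cap V_\rho$, a contradiction.
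\end{proof}

The lemma applies to $\cM$. Indeed, a first order deformation of weight zero is given by a symmetric $2$-cocycle on the free abelian group $M$, so it is trivial.

\begin{proof}[Proof of Theorem~\ref{thm-fano}\,{\rm(i)--(iii)}]
(i) Let $I$ be a finite set of elementary mutations of $f$. The closed fibre of the equivariant classifying map is $T$-stable. If it has positive dimension, then by Lemma~\ref{lem-brion} it contains a nonconstant homogeneous curve, and the induced deformation is equivariantly trivial. On this curve the $\vartheta_m$ form the canonical basis of Lemma~\ref{lem-summands}. So $\vartheta_m\vartheta_{-m}=1$ for all $m$. By \eqref{eq-ray} all $G_h$ equal $1$, a contradiction. Thus the classifying map is finite. In particular $|I|\le\dim\cM$, and we may take for $I$ the set of all elementary mutations.

(ii) Let $A$ be the reduced coordinate ring of $Z$, and put $f_Z=f_A$. Fix a primitive $R$, with ray $\rho$. Let $\Lambda$ be the graded coordinate ring of a component of $Z\cap V_\rho$ of maximal dimension. Apply Lemma~\ref{lem-summands}, and let $r$ be the number of elements $\alpha$.

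If all $\alpha$ vanish at a closed point of $\Spec\Lambda$, then the homogeneous curve through this point is trivial by Lemma~\ref{lem-filtration}. In characteristic zero, a curve in a miniversal base which induces the trivial deformation is constant. So the point is the origin, and $\dim\Lambda\le r$. The homogeneous curve through a general point has $r$ summands. By Proposition~\ref{prop-mutable}, $H_R(f_Z)$ has at least $r$ irreducible factors. Summing over $R$, Lemma~\ref{lem-brion} gives $\dim Z\le\mu(f_Z)$. Together with (i), this proves the formula for $\dim\cM$.

Now let $\cM_f\subseteq Z$. For each primitive $R$, take a homogeneous curve in the family of $f$ on which all roots of all $G_h$ are distinct and nonzero. Up to translation, its summands are the Newton polytopes of the irreducible factors of $H_R(f)$, with their multiplicities. Proposition~\ref{prop-mutable} gives
\begin{equation}\label{eq-both}
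f\preceq f_A\qquad\text{and}\qquad f\preceq f_A^\circ.
\end{equation}

(iii) If $Z\supseteq\cM_f$ is a component, then $\dim Z\le\mu(f_Z)=\mu(f)=\dim\cM_f$.
\end{proof}

\subsection{The singularities of the general fibre}
We use three standard facts from birational geometry. If a Cartier divisor $X$ in a normal $\QQ$-Gorenstein scheme is klt, then the pair is plt near $X$. The reduced part of a plt boundary is normal. For these see \cite[5.50, 5.51]{KM}. Finally, an exceptional divisor of log discrepancy at most one over a klt scheme is the only exceptional divisor of some projective birational morphism from a normal scheme \cite[Corollary~1.4.3]{BCHM}. The vanishing theorems and the minimal model program on which they rest hold for projective schemes over $\CC[[t]]$, see \cite{LM}.

\begin{proposition}\label{prop-terminal}
If $f_A-f_A^\circ$ is constant, then the geometric generic fibre of $\Proj B\to\Spec A$ is terminal.
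\end{proposition}

\begin{proof}
Suppose that it is not. Then the fibres over a dense open set are not terminal. By Lemma~\ref{lem-potential}, we may restrict to a general arc and assume that $A=\CC[[t]]$. Write $\cX=\Proj B$, $\cD=[\zeta=0]$ and $X=X_P$. The pair $(\cX,X)$ is plt.

\emph{Step 1: finding a lattice point.}
There is an exceptional divisor $E$ over the generic fibre with log discrepancy $\lambda\le1$. Let $\phi:\cY\to\cX$ extract it, and let $Y$ be the special fibre of $\cY$. The pair $(\cY,Y+(1-\lambda)E)$ is plt. So $Y$ is normal and birational to $X$.

By properness, $E\cap Y$ contains a prime divisor $\Gamma$ of $Y$. At its generic point, $\cY$ is smooth over $A$. The divisor $\Gamma$ is exceptional over $X$, with log discrepancy at most one. So its centre lies in the singular locus of $X$, hence in $\partial X$.

Put $\Delta=\phi^*\cD+(1-\lambda)E$, so that $K_\cY+\Delta=\phi^*(K_\cX+\cD)\sim0$. Then $\Delta$ is integral and effective, and it contains $\Gamma$. The pair $(X,\partial X)$ is log canonical. By adjunction, $\Gamma$ therefore has multiplicity exactly one in $\Delta|_Y$, and it is a toric divisor. Let $n\ne0$ be its primitive vector. From $\phi^*\cD\le\Delta$ we get $\ord_\Gamma(\partial X)\le1$, which means that $n\in P$.

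\emph{Step 2: finding a loop.}
The loop $\psi_n$ lifts to an arc in $Y$ which is transversal to $\Gamma$ at its generic point. By smoothness, it extends to a map $\Spec\kappa[[t,s]]\to\cY$ over $A$ which pulls $\Delta$ back to $[s=0]$. Elements of $F_k$ have poles bounded by $k\phi^*\cD\le k\Delta$. So this map is a loop $\psi$ with values in $\kappa[[t]]$, and it gives a point of the generic fibre of $\cO_n$.

A local equation of $E$ pulls back to a non-unit of $\kappa[[t,s]]$ which is not divisible by $t$. Hence $\psi$ meets $\phi(E)$ at a point with $t\ne0$. Since $\lambda\le1$, the set $\phi(E)$ lies in the non-smooth locus. So $\fJ$ vanishes at $\psi$, and $c_n^\circ<c_n$. As $n\neq0$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fano}\,{\rm(iv)}]
Let $f$ be rigid. By (iii), $Z=\cM_f$ is a component. By \eqref{eq-both}, its two potentials differ from $f$ only by constants. Now apply Proposition~\ref{prop-terminal}.
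\end{proof}

\end{document}
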